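\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bsa}{\boldsymbol{a}}
\newcommand{\bsb}{\boldsymbol{b}}
\newcommand{\bsk}{\boldsymbol{k}}
\newcommand{\bss}{\boldsymbol{s}}
\newcommand{\bst}{\boldsymbol{t}}
\newcommand{\bsu}{\boldsymbol{u}}
\newcommand{\bsv}{\boldsymbol{v}}
\newcommand{\bsx}{\boldsymbol{x}}
\newcommand{\bsy}{\boldsymbol{y}}
\newcommand{\bsz}{\boldsymbol{z}}
\newcommand{\bsxi}{\boldsymbol{\xi}}
\newcommand{\bszero}{\boldsymbol{0}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
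\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Ycal}{\mathcal{Y}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\av}[1]{\langle #1\rangle}
\allowdisplaybreaks

\title{Good lattice points beyond the Bakhvalov--Zaremba bound\\ in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\sloppy

\begin{abstract}
It has been known since 1959 that there are $d$-dimensional rank-1 lattice rules with $N$ points whose Zaremba index is at least of order $N/(\log N)^{d-1}$. We show that the exponent $d-1$ is not optimal in any dimension. For every $d\ge 3$, there are rules of every large size, up to a factor of three, whose Zaremba index is at least of order $N/(\log N)^{d-3/2}$. For every smoothness $\alpha>1$, the same rules improve Bakhvalov's error bound in the Korobov class by a factor of $(\log N)^{(\alpha-1)/2}$. The proof averages over the modulus as well as the generating vector, as Dick, Goda and Suzuki (2024) did for integration in the Wiener algebra. The conjectured exponent $d-2$ is not reached.
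\end{abstract}

{\small\noindent\textbf{AMS subject classifications:} 11H46, 11K38, 37A25, 65D30, 65D32}

\section{Introduction}
\subsection{Lattice rules and their quality}

The rank-1 lattice rule with modulus $N\in\NN$ and generating vector $\bsz\in\ZZ^d$ approximates the integral of a periodic function $f$ over $[0,1)^d$ by
\[ Q_{N,\bsz}(f)=\frac1N\sum_{h=0}^{N-1}f\left(\frac{h\bsz}{N}\right). \]
If the Fourier series of $f$ converges absolutely, the error equals the sum of $\hat f(\bsk)$ over the nonzero vectors of the dual lattice
\[ L(N,\bsz)=\{\bsk\in\ZZ^d\mid \bsk\cdot\bsz\equiv 0 \pmod N\}. \]

\begin{definition}
Let $r(\bsk)=\prod_{j=1}^d\max(1,|k_j|)$ and $\alpha>1$. We put
\[ \rho(N,\bsz)=\min_{\bsk\in L(N,\bsz)\setminus\{\bszero\}}r(\bsk)\qquad\text{and}\qquad P_\alpha(N,\bsz)=\sum_{\bsk\in L(N,\bsz)\setminus\{\bszero\}}r(\bsk)^{-\alpha}. \]
The number $\rho(N,\bsz)$ is called the \emph{Zaremba index}.
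\end{definition}

Both quantities describe worst-case errors. On the unit ball of the subspace of the Wiener algebra with norm $\sum_{\bsk}|\hat f(\bsk)|r(\bsk)^\alpha$, the worst-case error of $Q_{N,\bsz}$ is $\rho(N,\bsz)^{-\alpha}$. On the unit ball of the Korobov class, with norm $\sup_{\bsk}|\hat f(\bsk)|r(\bsk)^\alpha$, it is $P_\alpha(N,\bsz)$. We refer to \cite{DKP22,N92} for background.

\subsection{Known results}

Following the work of Korobov \cite{K59}, Bakhvalov \cite{B59} showed that for prime $N$ there are generating vectors with
\begin{equation}\label{eq:classical}
\rho(N,\bsz)\ge c_d\frac{N}{(\log N)^{d-1}}\qquad\text{and}\qquad P_\alpha(N,\bsz)\le C_{d,\alpha}\frac{(\log N)^{\alpha(d-1)}}{N^\alpha}.
\end{equation}
Zaremba \cite{Z74} extended the first bound to all $N$; see also \cite[Theorem~5.12]{N92} and \cite[Section~4.2]{DPSUY}. The exponent $d-1$ comes from a union bound over the roughly $(\log N)^{d-1}$ dyadic boxes that cover a hyperbolic cross.

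For $d=2$, the Fibonacci rules have a Zaremba index of order $N$, so \eqref{eq:classical} is not sharp. It is an old question whether \eqref{eq:classical} can be improved in every dimension. A conjecture usually attributed to Zaremba predicts the exponent $d-2$ in the first bound. For $P_\alpha$, the known lower bound has order $N^{-\alpha}(\log N)^{d-1}$ \cite{S63}. For $d\ge3$, we know of no published result that lowers either exponent in \eqref{eq:classical}, even along a sequence of moduli.

There has been progress on neighbouring problems. Bykovskii \cite{By12} improved the classical discrepancy bound for lattice point sets. Moshchevitin, Murphy and Shkredov \cite{MMS} went beyond the union bound for $d=2$ and a prescribed prime modulus. For real vectors in place of $\bsz/N$, Badziahin \cite{Ba13} and Fregoli and Kleinbock \cite{FK} did so by Cantor-type constructions. These constructions do not carry over to lattice rules, since controlling frequencies up to $N$ requires prescribing the vector to a precision of about $N^{-2}$.

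Averaging over the modulus appears in the paper of Dick, Goda and Suzuki \cite{DGS24} on tractability in subspaces of the Wiener algebra, which builds on \cite{G23,KKNU19}. They let the modulus vary over a dyadic range and bound the resulting exponential sums for each modulus. The exceptional moduli do little harm, because they all divide a fixed nonzero integer, which has few prime divisors.

\subsection{Summary of the results}

Let $d\ge3$. For every large $n$ we obtain a modulus $N\in[2^n,3\cdot2^n]$ and a single generating vector $\bsz$ with the following properties.
\begin{enumerate}
\item (Theorem~\ref{thm:rho}) The Zaremba index is at least $c_dN/(\log N)^{d-3/2}$.
\item (Theorem~\ref{thm:P}) For every $\alpha>1$, the exponent $\alpha(d-1)$ in \eqref{eq:classical} can be replaced by $\alpha(d-1)-(\alpha-1)/2$.
\end{enumerate}
Thus neither exponent in \eqref{eq:classical} is optimal in any dimension. The first result closes half of the gap to the conjectured exponent, and we do not prove that conjecture. Both results are existence statements, and the modulus cannot be prescribed exactly.

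The varying modulus enters twice. First, when $N$ and $\bsz$ are both random, the dual lattice is generated by an integer matrix whose \emph{rows are locally independent}. This lets us show that the presence of a lattice point in a given box is almost independent of what happens in all boxes whose longest side is much shorter. Second, for the most elongated boxes we need exponential sums whose modulus is a minor of this matrix. Their exceptional primes divide a fixed integer, and we avoid them by averaging over that modulus, which resembles an argument in \cite{DGS24}.

The other tools are borrowed. We use a one-sided local lemma in the manner of Peres and Schlag \cite{PS10}, and the iterated Cauchy--Schwarz inequality of \cite{BNS92,Go07}. We combine van der Corput's inequality with mixing, as Venkatesh \cite{V10} did. Uniformity norms of algebraic phases were estimated for prime moduli in \cite{FKM13}.

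\section{Lower bound on the Zaremba index}\label{sec:rho}

Our first result is the following.

\begin{theorem}\label{thm:rho}
For every $d\ge3$ there are $c_d>0$ and $n_d$ such that, for every integer $n\ge n_d$, there exist $N\in[2^n,3\cdot2^n]$ and $\bsz\in\ZZ^d$ with
\[ \rho(N,\bsz)\ge c_d\frac{N}{(\log N)^{d-3/2}}. \]
\end{theorem}

From now on $d\ge3$ is fixed, $n$ is sufficiently large, and
\[ X=2^n,\qquad m=\lceil\sqrt n\,\rceil. \]
Constants, including those implied by $\ll$ and $O(\cdot)$, depend only on $d$ unless indicated otherwise. Logarithms are to base $2$. We write $\|\cdot\|$ for the largest absolute value of an entry of a vector or matrix, $\tau$ for the divisor function, $\II$ for an indicator, and $e(x)=\exp(2\pi\mathrm{i}x)$.

For a subgroup $L\subset\ZZ^d$ of finite index $N=N(L)$, let $q_j(L)$ be the index in $\ZZ^{d-1}$ of the projection of $L$ that omits coordinate $j$. If $q_1(L)=1$, then
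\begin{equation}\label{eq:rank1}
L=\{(k_1,\bsu)\in\ZZ\times\ZZ^{d-1}\mid k_1\equiv\bsu\cdot\bsz'\pmod N\}
\end{equation}
for a unique $\bsz'$ modulo $N$. In this case $L=L(N,(1,-\bsz'))$, and we put $\bsxi=\bsz'/N$. With $w(s)=\max(0,1-|s-2|)$, we average over all $L$ by
\[ \av{\Psi}=X^{-d}\sum_L w(N(L)/X)\,\Psi(L). \]

Next we introduce the boxes. For $\bsa\in\NN_0^d$, write $|\bsa|=\sum_ja_j$, $2^{\bsa}=\mathrm{diag}(2^{a_1},\dots,2^{a_d})$ and $B_{\bsa}=2^{\bsa}[-1,1]^d$. Rounding up each $\log\max(1,|k_j|)$ shows that, for $l\in\NN$,
\begin{equation}\label{eq:cover}
\{\bsk\in\ZZ^d\mid r(\bsk)\le 2^{l-d}\}\subset\bigcup_{|\bsa|=l}B_{\bsa}.
\end{equation}
Let $\kappa$ be an integer with $0\le\kappa\le d\log n$, and let
\[ \Acal=\{\bsa\in\NN_0^d\mid n-\kappa\le|\bsa|\le n+\kappa^2\}. \]
For $\bsa\in\Acal$ with $|\bsa|=n-\kappa+\nu$, put
\[ \beta_{\bsa}=2^{-\nu}(\nu+1)^{-2},\qquad \delta_{\bsa}=\beta_{\bsa}2^{|\bsa|-n}=2^{-\kappa}(\nu+1)^{-2}. \]
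Let $\psi(\bsx)=\min(1,\max(0,2-\|\bsx\|))$. For any lattice $\Lambda\subset\RR^d$ and any $S\subset\Acal$, define
\[ \phi_{\bsa}(\Lambda)=\min\Big(1,\ \beta_{\bsa}\sum_{\bsk\in\Lambda\setminus\{\bszero\}}\psi(2^{-\bsa}\bsk)\Big),\qquad G_S=\prod_{j=1}^d\II(q_j=1)\prod_{\bsa\in S}(1-\phi_{\bsa}). \]

\begin{lemma}\label{lem:count}
The number of $L$ with $N(L)\le4X$ and $q_1(L)=q$ is $O(X^d\tau(q)^{d-2}q^{-2})$. Moreover, $\av{1}\ll1$ and $\av{G_\emptyset}\gg1/n$.
\end{lemma}

\begin{proof}
By the Hermite normal form, $\ZZ^{d-1}$ has at most $\tau(q)^{d-2}q^{d-2}$ subgroups of index $q$. The lattice $L$ is determined by its projection, the integer $N/q\le4X/q$, and a homomorphism from the projection to $\ZZ/(N/q)\ZZ$. There are at most $(4X/q)^d$ choices for the last two. This proves the first claim, and summing over $q$ proves the second. For the third, there are $\gg X/n$ primes $N\in[3X/2,5X/2]$. For each of them, the $(N-1)^{d-1}$ vectors $\bsz'$ without a zero component give lattices with $q_1=\dots=q_d=1$.
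\end{proof}

The main work lies in the next estimate, which is proved in Section~\ref{sec:dec}.

\begin{proposition}\label{prop:main}
There is an integer $K\ge8$, depending only on $d$, with the following property. If $\bsa\in\Acal$ and $S\subset\Acal$ satisfy $\|\bsa'\|\le\|\bsa\|-Km$ for all $\bsa'\in S$, then
\[ \av{\phi_{\bsa}G_S}\le K\delta_{\bsa}\av{G_S}+2^{-m}. \]
\end{proposition}

\begin{corollary}\label{cor:exist}
There are $\kappa$ with $2^\kappa\asymp n^{d-3/2}$ and a lattice $L=L(N,\bsz)$ with $X\le N\le3X$ such that the numbers
\[ Z(\nu)=\big|\{\bsk\in L\setminus\{\bszero\}\mid r(\bsk)\le2^{n-\kappa-d+\nu}\}\big| \]
satisfy $Z(0)=0$ and $Z(\nu)\ll\sqrt n\,2^\nu(\nu+1)^2$ for $1\le\nu\le\kappa^2$.
\end{corollary}

\begin{proof}
Let $\kappa$ be the least integer with $2^\kappa\ge16dK^2m(2n)^{d-2}$. Then $\kappa\le d\log n$ for large $n$. For $i\ge-1$, put
\[ S_i=\{\bsa\in\Acal\mid\|\bsa\|<iKm\},\qquad A_i=\av{G_{S_i}}. \]
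We have $S_{-1}=S_0=\emptyset$ and $S_I=\Acal$ for some $I\le m/2$. The set $S_{i+1}\setminus S_i$ has at most $dKm(2n)^{d-2}$ elements with a given value of $|\bsa|$. Hence the sum of $K\delta_{\bsa}$ over this set is at most $1/8$. For $i\ge0$, Proposition~\ref{prop:main} gives
\[ A_{i+1}\ge A_i-\sum_{\bsa\in S_{i+1}\setminus S_i}\av{\phi_{\bsa}G_{S_{i-1}}}\ge A_i-\frac{A_{i-1}}8-|\Acal|2^{-m}. \]
Suppose that $i<I$ and $A_j\ge A_{j-1}/2$ for $0\le j\le i$. Lemma~\ref{lem:count} yields $A_i\gg2^{-m/2}/n$, so that $|\Acal|2^{-m}\le A_i/4$. It follows that $A_{i+1}\ge A_i/2$. By induction, $\av{G_{\Acal}}\gg2^{-m/2}/n$.

Since $\av1\ll1$, some $L$ with $X\le N(L)\le3X$ satisfies $G_{\Acal}(L)\ge2^{-m}$. This lattice has the form \eqref{eq:rank1}, all $\phi_{\bsa}(L)$ are less than $1$, and $\sum_{\bsa}\phi_{\bsa}(L)\le m$. In particular, the minimum defining $\phi_{\bsa}(L)$ equals its second argument, so $B_{\bsa}$ contains at most $\phi_{\bsa}(L)/\beta_{\bsa}$ nonzero points of $L$. This is less than $1$ when $|\bsa|=n-\kappa$. Both claims now follow from \eqref{eq:cover}.
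\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rho}]
For the lattice of Corollary~\ref{cor:exist}, the equality $Z(0)=0$ means that $\rho(N,\bsz)>2^{n-\kappa-d}\gg N/(\log N)^{d-3/2}$.
\end{proof}

\section{Numerical integration in the Korobov class}

The same rules improve the second bound in \eqref{eq:classical}.

\begin{theorem}\label{thm:P}
The pair $(N,\bsz)$ in Theorem~\ref{thm:rho} can be chosen such that, for all $\alpha>1$,
\[ P_\alpha(N,\bsz)\le C_{d,\alpha}\frac{(\log N)^{\alpha(d-1)-(\alpha-1)/2}}{N^\alpha}. \]
\end{theorem}

\begin{proof}
Take the lattice $L$ from the proof of Corollary~\ref{cor:exist}. A box $B_{\bsa}$ with $|\bsa|=n-\kappa+\nu$ is covered by $O(2^\nu)$ translates of $\frac12B_{\bsa'}$, for some $\bsa'$ with $|\bsa'|=n-\kappa$. As $L\cap B_{\bsa'}=\{\bszero\}$, each translate contains at most one point of $L$. Thus \eqref{eq:cover} gives $Z(\nu)\ll(n+\nu)^{d-1}2^\nu$ for all $\nu\ge0$. Using this for $\nu>\kappa^2$, we obtain
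\begin{align*}
P_\alpha(N,\bsz)&\le\sum_{\nu\ge1}Z(\nu)2^{-\alpha(n-\kappa-d+\nu-1)}\\
&\ll_\alpha2^{-\alpha(n-\kappa)}\Big(\sqrt n+\sum_{\nu>\kappa^2}(n+\nu)^{d-1}2^{-(\alpha-1)\nu}\Big).
\end{align*}
The last sum is $O_\alpha(1)$, because $\kappa^2\gg(\log n)^2$. Hence $P_\alpha(N,\bsz)\ll_\alpha N^{-\alpha}n^{\alpha(d-3/2)+1/2}$, which is the stated bound.
\end{proof}

\section{Decorrelation of boxes}\label{sec:dec}

It remains to prove Proposition~\ref{prop:main}. In this section $R$ denotes a power of $2$ with $\sqrt n\le\log R\le n^{2/3}$. In particular, $|\Acal|\le R$. We regard a function of lattices also as a function of invertible matrices $g$, evaluated at $g\ZZ^d$.

\subsection{Reduction to independent rows}

\begin{lemma}\label{lem:lip}
For every lattice $\Lambda\subset\RR^d$ and every invertible matrix $I+E$,
\begin{equation}\label{eq:lip}
|\phi_{\bsa}((I+E)\Lambda)-\phi_{\bsa}(\Lambda)|\ll\|2^{-\bsa}E2^{\bsa}\|.
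\end{equation}
\end{lemma}

\begin{proof}
We may assume that the norm $\varepsilon$ on the right is small and that one of the two values is less than $1$. By symmetry, let $\phi_{\bsa}(\Lambda)<1$. Then $|\Lambda\cap B_{\bsa}|\le2/\beta_{\bsa}$. Covering $3B_{\bsa}$ by translates of $\frac12B_{\bsa}$ gives $|\Lambda\cap3B_{\bsa}|\ll1/\beta_{\bsa}$. Only these points contribute to the two sums, and each value of $\psi$ changes by $O(\varepsilon)$.
\end{proof}

We work with real matrices $h$ satisfying
\begin{equation}\label{eq:region}
\|h\|\le3R^d,\qquad 1/2\le|\det h|\le4.
\end{equation}
For these, $\|h^{-1}\|\le R^{O(1)}$. Consequently a lattice has at most $R^{O(1)}$ bases satisfying \eqref{eq:region}.

Let $\eta=R^{-C_0}$, where the integer $C_0$ is fixed in the next lemma. Let $\bsb\in\NN_0^d$ satisfy
\begin{equation}\label{eq:b}
|\bsb|=n,\qquad b_1\ge n/(2d),\qquad \eta2^{b_j}\ge1\quad\text{for all $j$}.
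\end{equation}
A \emph{cell} is the set $Q$ of integer matrices $g$ such that $h=2^{-\bsb}g$ lies in a given half-open cube of side $\eta$ on which \eqref{eq:region} holds. For a uniformly random $g\in Q$ the entries are independent, and those of row $j$ range over $\eta2^{b_j}$ consecutive integers. Thus $|Q|=\eta^{d^2}X^d$.

We call $g$ \emph{primitive} if its rows $3,\dots,d$ map $\ZZ^d$ onto $\ZZ^{d-2}$. We call $F_2,\dots,F_d:Q\to[0,1]$ \emph{admissible} if $F_j$ does not depend on row $j$, and $F_2$ vanishes on matrices that are not primitive.

\begin{lemma}\label{lem:cell}
Let $C_0$ be a sufficiently large constant. Assume \eqref{eq:b}, and let $S\subset\Acal$ satisfy $\|\bsa'\|<b_1-\kappa$ for all $\bsa'\in S$. For every function $\Psi$ of lattices with $|\Psi|\le1$, there are a cell $Q$ and admissible functions such that
\[ |\av{\Psi G_S}|\ll R^{-1}+R^{O(1)}\Big|\EE_{g\in Q}\,\Psi(g)\,\II(q_1(g)=1)\prod_{j=2}^dF_j(g)\Big|. \]
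\end{lemma}

\begin{proof}
Call $L$ degenerate if it contains a vector $\bsk\ne\bszero$ with $\|2^{-\bsb}\bsk\|\le1/R$. For a lattice \eqref{eq:rank1} with $N\ge X$, such a vector has $\bsu\ne\bszero$, and there are $O(X2^{-b_1})$ possible $\bsu$. Given $N$ and $\bsu$, the proportion of $\bsz'$ for which a suitable $k_1$ exists is $O((2^{b_1}/R+\gcd(\bsu,N))/N)$. The divisor bound and \eqref{eq:b} give
\[ \sum_{N\le3X}\gcd(\bsu,N)\le3X\tau(\gcd(\bsu))\ll X2^{b_1}/R. \]
Hence degenerate lattices contribute $O(1/R)$ to $\av{\Psi G_S}$.

Apply the formula for $\psi$ also to matrices, and put
\[ \chi(h)=\frac{\psi(R^{-d}h)}{\max\big(1,\sum_{\gamma\in\GL_d(\ZZ)}\psi(R^{-d}h\gamma)\big)}. \]
Then $\sum_\gamma\chi(h\gamma)\le1$, with equality if $h\ZZ^d$ has a basis of norm at most $R^d$. If $L$ is not degenerate and $N(L)\le 3X$, Minkowski's second theorem shows that $2^{-\bsb}L$ has a basis of norm $O(R^{d-1})$. Therefore
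\begin{equation}\label{eq:unfold}
\av{\Psi G_S}=X^{-d}\sum_{g\in\ZZ^{d\times d}}w(|\det h|)\chi(h)\Psi(g)G_S(g)+O(R^{-1}),\qquad h=2^{-\bsb}g.
\end{equation}
Tile the matrix space by cubes of side $\eta$. For large $C_0$, every cube meeting the support of the weight $w(|\det h|)\chi(h)$ satisfies \eqref{eq:region}. These cubes have total volume $R^{O(1)}$, and on each of them the weight is $R^{O(1)}$-Lipschitz. Here the exponents do not depend on $C_0$.

Let $\bsa'\in S$. Since $a'_1-b_1<-\kappa\le|\bsa'|-|\bsb|$, the maximum of $a'_j-b_j$ is attained at some $j\ge2$. Changing row $j$ of $g$ within its cell multiplies $g$ from the left by $I+E$, where $E$ is supported on row $j$ and $\|2^{-\bsb}E2^{\bsb}\|\le\eta R^{O(1)}$. Passing from $\bsb$ to $\bsa'$ multiplies the entry $(j,k)$ by
\[ 2^{(a'_k-b_k)-(a'_j-b_j)}\le1. \]
By \eqref{eq:lip}, we may freeze row $j$ in $\phi_{\bsa'}$ at a cost of $\eta R^{O(1)}$.

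On each cell, let $F_j$ be the product of $\II(q_j=1)$ and all frozen factors $1-\phi_{\bsa'}$ assigned to $j$. These functions are admissible, since $q_j$ does not depend on row $j$, and $q_2=1$ implies primitivity. Replace also the weight by a constant on each cell. The total change in \eqref{eq:unfold} is $\eta R^{O(1)}$, which is at most $R^{-1}$ for large $C_0$. There are $R^{O(1)}$ cells, and we choose the one with the largest contribution.
\end{proof}

To remove the functions $F_j$, we use the following inequality \cite{BNS92,Go07}. Let $x_j$, $j\in J$, be independent random variables, let $|F_j|\le1$, and suppose that $F_j$ does not depend on $x_j$. One application of the Cauchy--Schwarz inequality for each $j$ gives, for bounded $f$,
\begin{equation}\label{eq:CS}
\Big|\EE\, f(x)\prod_{j\in J}F_j(x)\Big|^{2^{|J|}}\le\EE\prod_{\omega\in\{0,1\}^J}\mathcal C^{|\omega|}f(x^\omega).
\end{equation}
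Here $x^0,x^1$ are independent copies of $x$, $x^\omega=(x_j^{\omega_j})_{j\in J}$, and $\mathcal C$ is complex conjugation.

\subsection{Boxes with at least two long sides}

Fix $\bsa\in\Acal$. For real $N>0$, let $\Ycal_N$ be the set of lattices $\Lambda\subset\RR^2\times\ZZ^{d-2}$ of covolume $N$ that project onto $\ZZ^{d-2}$. Such a lattice is given by a plane lattice $\Lambda_0$ of covolume $N$ and $d-2$ points of $\RR^2/\Lambda_0$. Let $\mu_N$ be the probability measure under which $\Lambda_0$ is Haar distributed and the points are independent and uniform.

We let $\SL_2(\RR)$ act on the first two coordinates of $2^{-\bsa}\Lambda$. This action preserves $\mu_N$. Let $U_s$ be the element that adds $s$ times the first of these coordinates to the second. Suppose that $\Phi:\Ycal_N\to[-1,1]$ changes by at most $B|\theta|$ under the rotation through any angle $\theta$, where $B\ge1$. Then, for $s\neq0$,
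\begin{equation}\label{eq:mix}
\int\Phi\cdot(\Phi\circ U_s)\rd\mu_N=\Big(\int\Phi\rd\mu_N\Big)^2+O(B^2|s|^{-1/2}).
\end{equation}

This standard mixing estimate follows from the temperedness of the representation on the functions of mean zero. For functions of $\Lambda_0$ alone, temperedness is the absence of exceptional eigenvalues for $\SL_2(\ZZ)$. The orthogonal complement is a sum of representations of $\SL_2(\RR)\ltimes\RR^2$ without $\RR^2$-fixed vectors, one for each point, and their restrictions to $\SL_2(\RR)$ are tempered \cite[Chapter~V]{HT92}. In a tempered representation, the matrix coefficients of $U_s$ between unit eigenvectors of the rotations are $O(|s|^{-1/2})$ \cite{CHH88}. Finally, by Parseval's identity the norms of the rotational Fourier components of $\Phi$ have sum $O(B)$.

\begin{lemma}\label{lem:mix}
Let $f:\Ycal_N\to[-1,1]$ have mean zero and satisfy the bound \eqref{eq:lip}. Let $H\ge2$ and $H_j=H^{40^{j-2}}$ for $2\le j\le d+1$. For $\bss=(s_3,\dots,s_d)$, put
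\[ \Gamma_{\bss}(\Lambda)=\Big|\frac1{H_{d+1}}\int_0^{H_{d+1}}\prod_{\sigma\in\{0,1\}^{d-2}}f(U_{s_0+\sigma\cdot\bss}\Lambda)\rd s_0\Big|. \]
If $H_j^{1/2}\le|s_j|\le H_j^2$ for $3\le j\le d$, then $\int\Gamma_{\bss}\rd\mu_N\ll1/H$.
\end{lemma}

\begin{proof}
Let $f_2=f$ and $f_j=f_{j-1}\cdot(f_{j-1}\circ U_{s_j})$. Conjugating a rotation by $U_s$ shows that $f\circ U_s$ has $B\ll1+s^2$. Hence $f_j$ has $B\ll H_j^4$, and \eqref{eq:mix} gives
\[ \int f_j\rd\mu_N=\Big(\int f_{j-1}\rd\mu_N\Big)^2+O(H_{j-1}^8H_j^{-1/4}). \]
By induction, all these means are $O(H^{-2})$. Expanding the square and applying \eqref{eq:mix} to $f_d$, we get $\int\Gamma_{\bss}^2\rd\mu_N\ll H^{-4}+H_d^8H_{d+1}^{-1/2}\ll H^{-2}$.
\end{proof}

\begin{lemma}\label{lem:two}
There is a constant $C_1$ with the following property. If $a_1=\|\bsa\|$, $a_2\ge C_1\log R$, and $\|\bsa'\|\le a_1-C_1\log R$ for all $\bsa'\in S$, then
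\[ \av{\phi_{\bsa}G_S}\ll\delta_{\bsa}\av{G_S}+R^{-1}. \]
\end{lemma}

\begin{proof}
Let $W=C\log R$ and $C_1=(d+1)C$, where the integer $C$ is chosen last. No exponent in $R^{O(1)}$ below depends on $C$. Put $b_j=a_j+W$ for $j\ge2$, and define $b_1$ by $|\bsb|=n$. Then $b_1-\kappa>a_1-dW$ and $a_1\ge(n-\kappa)/d$, so Lemma~\ref{lem:cell} applies. Moreover,
\begin{equation}\label{eq:V}
b_1,b_2\ge(d+2)W,\qquad 2^{2W}\le V:=2^{(a_1-b_1)-(a_2-b_2)}=2^{dW+|\bsa|-n}\le2^{(d+1)W}.
\end{equation}

Let $\bar\phi(N)=\int\phi_{\bsa}\rd\mu_N$. For each value of the last $d-2$ coordinates, the expected number of nonzero lattice points in a plane set equals its area divided by $N$. This is Siegel's formula \cite{Si45} for the value $\bszero$, and follows from the uniform distribution of the points otherwise. Hence $\bar\phi(N)\ll\delta_{\bsa}$ for $N\ge X$. Scaling one coordinate and using \eqref{eq:lip}, we also get $|\bar\phi(N')-\bar\phi(N)|\ll|N'/N-1|$. Thus
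\[ f(g)=\phi_{\bsa}(g)-\bar\phi(|\det g|) \]
satisfies \eqref{eq:lip} and has mean zero on each $\Ycal_N$. It suffices to show that $|\av{fG_S}|\ll R^{-1}$.

We claim that there is $c=c(d)>0$ such that, for every cell and all admissible functions,
\begin{equation}\label{eq:claim}
\Xi:=\Big|\EE_{g\in Q}f(g)\prod_{j=2}^dF_j(g)\Big|\le R^{O(1)}2^{-cW}.
\end{equation}
Steps 1--4 prove this claim. In them, $\varepsilon$ stands for any quantity of size at most $R^{O(1)}2^{-W}$, and $H$ is defined by $H_{d+1}=2^{W/2}$.

\smallskip\noindent\emph{Step 1: removing the functions $F_j$.}
Let $\lambda_1,\dots,\lambda_d$ be the rows of $2^{-\bsb}g$. Apply \eqref{eq:CS} to $fF_2$ with $J=\{3,\dots,d\}$, and Jensen's inequality to the first two rows. As $F_2$ does not depend on row $2$,
\[ \Xi^{2^{d-2}}\le\EE\Big[\II(g^0\text{ primitive})\Big|\EE_{\lambda_2}\prod_\omega f(g^\omega)\Big|\Big], \]
where $2^{-\bsb}g^\omega$ has rows $\lambda_1,\lambda_2,\lambda_3^{\omega_3},\dots,\lambda_d^{\omega_d}$. By \eqref{eq:lip}, $f$ is $R^{O(1)}V$-Lipschitz as a function of these rows. The rows $\lambda_1,\lambda_2$ lie on grids of mesh $2^{-b_1},2^{-b_2}$. By \eqref{eq:V}, we may therefore replace them by continuous uniform variables in their cubes, at a cost of $\varepsilon$.

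\smallskip\noindent\emph{Step 2: removing the factors with $\omega\ne0$.}
Fix all rows except $\lambda_2$, and write $f_0(\lambda_2)=f(g^0)$. Let $\Theta_j(\lambda_2)$ be the product of those $f(g^\omega)$ for which $j$ is the first index with $\omega_j=1$. In these matrices $\lambda_j^1$ is row $j$. Since $a_2-b_2=a_j-b_j$, \eqref{eq:lip} gives
\begin{equation}\label{eq:inv}
\Theta_j(\lambda_2+t\lambda_j^1)=\Theta_j(\lambda_2)+O(|t|).
\end{equation}
All shifts of $\lambda_2$ below have length at most $R^{O(1)}H_{d+1}/V$. They keep the matrices invertible and change an average of a bounded function by $\varepsilon$.

Let $t_j$ be the difference of two independent uniform variables in $[0,H_j/V]$. For any real function $\Phi$ with $|\Phi|\le1$, \eqref{eq:inv} and the Cauchy--Schwarz inequality give
\begin{align*}
|\EE_{\lambda_2}\Theta_j\Phi|^2&\le\EE_{\lambda_2}\big|\EE_{t\in[0,H_j/V]}\Phi(\lambda_2+t\lambda_j^1)\big|^2+\varepsilon\\
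&=\EE_{t_j}\EE_{\lambda_2}\Phi(\lambda_2)\Phi(\lambda_2+t_j\lambda_j^1)+\varepsilon.
\end{align*}
Products of a bounded number of translates of $\Theta_k$ still satisfy \eqref{eq:inv} with $j=k$. We can thus apply this inequality for $j=3,\dots,d$ in turn. Afterwards we shift $\lambda_2$ by $t_0\lambda_1$, with $t_0$ uniform in $[0,H_{d+1}/V]$. With all $t_j$ independent, Jensen's inequality yields
\begin{equation}\label{eq:vdc}
\Xi^{4^{d-2}}\le\EE\Big[\II(g^0\text{ primitive})\prod_{\sigma\in\{0,1\}^{d-2}}f_0\Big(\lambda_2+t_0\lambda_1+\sum_{j=3}^d\sigma_jt_j\lambda_j^1\Big)\Big]+\varepsilon.
\end{equation}

\smallskip\noindent\emph{Step 3: passing to shears.}
Expand $\lambda_j^1$ in the rows of $h^0=2^{-\bsb}g^0$, and let $c_j$ be the coefficient of $\lambda_1$. All coefficients have absolute value at most $R^{C'}$ for some $C'=O(1)$. Put $s_0=Vt_0$, $s_j=Vc_jt_j$ and $s=s_0+\sigma\cdot\bss$.

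In the coordinates $2^{-\bsa}\bsk$, the shift in \eqref{eq:vdc} multiplies the lattice by $U_s+E$ with $\|E\|\le R^{O(1)}H_{d+1}/V$. Here we used that $a_k-b_k$ is the same for all $k\ge2$. Now $U_s+E=(I+EU_{-s})U_s$, and $\|EU_{-s}\|\le R^{O(1)}H_{d+1}^2/V\le\varepsilon$. Using \eqref{eq:lip} and averaging over $t_0$, we obtain
\begin{equation}\label{eq:shear}
\Xi^{4^{d-2}}\le\EE\big[\II(g^0\text{ primitive})\,\Gamma_{\bss}(g^0)\big]+\varepsilon.
\end{equation}

The vector $\bss$ still depends on $g^0$. The coefficient $c_j$ is the product of $\lambda_j^1$ with the first column of $(h^0)^{-1}$, whose norm is at least $R^{-O(1)}$. The row $\lambda_j^1$ is independent of $h^0$ and uniform on a grid of mesh at most $2^{-W}$ in its cube. Hence $|c_j|\ge H^{-1/(2d)}$ for all $j$, except with probability $R^{O(1)}H^{-1/(2d)}$.

On this event, the conditional density of $\bss$ given all rows is at most $R^{O(1)}H^{1/2}$ times the uniform density on $\prod_j[-R^{C'}H_j,R^{C'}H_j]$. We take $C$ so large that $R^{C'}\le H$. A uniform point of this box then satisfies the hypothesis of Lemma~\ref{lem:mix}, except with probability $O(1/H)$.

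\smallskip\noindent\emph{Step 4: averaging over the lattice.}
Fix such a point $\bss$. The law of $g^0$ is $(\eta^{d^2}X^d)^{-1}$ times a restriction of the product of Lebesgue measure on the first two rows and counting measure on the other rows. This product measure is invariant under right multiplication by $\GL_d(\ZZ)$.

Every primitive matrix is equivalent to one whose last $d-2$ rows are $(0\ \ I)$. Write its first two rows as $(A\ \ A')$, where $A$ is a $2\times2$ matrix and the columns of $A'$ are taken modulo $A\ZZ^2$. With $N=|\det A|$, Lebesgue measure in $A$ is a constant times $N\rd N$ times Haar measure, and $A'$ ranges over a torus of volume $N^{d-2}$. The induced measure on lattices is therefore a constant times $N^{d-1}\rd N\rd\mu_N$. Each lattice has at most $R^{O(1)}$ bases in the cube, so Lemma~\ref{lem:mix} gives
\[ \EE\big[\II(g^0\text{ primitive})\,\Gamma_{\bss}(g^0)\big]\le\frac{R^{O(1)}}{X^{d}}\int_{X/2}^{4X}N^{d-1}\int\Gamma_{\bss}\rd\mu_N\rd N\le\frac{R^{O(1)}}H. \]
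By Step 3, the right side of \eqref{eq:shear} is at most $R^{O(1)}H^{-1/(2d)}$. This proves \eqref{eq:claim}.

\smallskip\noindent\emph{Step 5: the condition $q_1=1$.}
For $Y\ge1$, M\"obius inversion gives
\[ \II(q_1=1)=\sum_{q\le Y}\mu(q)\,\II(q\mid q_1)+O\big(\tau(q_1)\II(q_1>Y)\big). \]
By Lemma~\ref{lem:count}, the mean of the error term over a cell is at most $R^{O(1)}Y^{-1/2}$. The number $q_1$ is the greatest common divisor of the maximal minors of rows $2,\dots,d$. So $\II(q\mid q_1)$ is a sum of at most $q^{d^2}$ products of indicators, each of which prescribes one of these rows modulo $q$. Absorb the indicator for row $2$ into $F_3$, and the others into $F_2$. The resulting functions are admissible. Lemma~\ref{lem:cell} and \eqref{eq:claim} now give
\[ |\av{fG_S}|\ll R^{-1}+R^{O(1)}\big(Y^{-1/2}+Y^{d^2+1}2^{-cW}\big). \]
This is $O(R^{-1})$ if we first take $Y$ to be a large power of $R$ and then take $C$ large.
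\end{proof}

\subsection{Boxes with only one long side}

If only one side of the box is long, the second row cannot be treated as a continuous variable. We use exponential sums instead. Recall that $\bsxi=\bsz'/N$.

\begin{lemma}\label{lem:one}
There is a constant $C_2$ with the following property. If $\bsu\in\ZZ^{d-1}$, $0<\|\bsu\|\le R$, and $\|\bsa'\|\le n-C_2\log R$ for all $\bsa'\in S$, then
\[ |\av{e(\bsu\cdot\bsxi)G_S}|\ll R^{-1}. \]
\end{lemma}

\begin{proof}
Let $W=C\log R$ and $C_2=dC$, where the integer $C\ge2C_0$ is chosen last. Lemma~\ref{lem:cell} applies with $\bsb=(n-(d-1)W,W,\dots,W)$. Put $T=\eta2^W\ge2^{W/2}$. It suffices to bound the average over the cell by $R^{O(1)}T^{-c}$ with $c=c(d)>0$. Write
\[ g=\begin{pmatrix}t_1&M_1\\ \bst&M\end{pmatrix},\qquad \bst=(t_2,\dots,t_d)^\top,\qquad D=|\det M|. \]
Each entry of $\bst$ and $M$ ranges over $T$ consecutive integers. By the Schwartz--Zippel lemma, $D=0$ has probability $O(1/T)$, and we discard this case.

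\smallskip\noindent\emph{Step 1: the phase.}
We have $q_1(g)=1$ if and only if $\bst$ generates the group $\mathcal G=\ZZ^{d-1}/M\ZZ^{d-1}$ of order $D$. In that case, choose $l\in\ZZ$ and $\bsv\in\ZZ^{d-1}$ with $l\bst+M\bsv=\bsu$. The corresponding lattice vector $(k_1,\bsu)$ has
\[ k_1=lt_1+M_1\bsv=l\,\frac{\det g}{\det M}+M_1M^{-1}\bsu. \]
By \eqref{eq:rank1}, $\bsu\cdot\bsxi\equiv k_1/N\pmod1$. Cramer's rule and $D\ge1$ give $|M_1M^{-1}\bsu|/N\le R^{O(1)}2^{-W}$. With an error of this size, we may replace $e(\bsu\cdot\bsxi)\II(q_1=1)$ by
\[ \Phi(\bst)=\begin{cases}e(\pm l/D)&\text{if $\bst$ generates $\mathcal G$ and $l\bst=\bsu$ in $\mathcal G$},\\0&\text{if $\bst$ does not generate $\mathcal G$}.\end{cases} \]
The sign depends only on $M$ and the cell, since $\det g$ has constant sign on a cell.

\smallskip\noindent\emph{Step 2: complete sums.}
Fix $M$ and the first row, and apply \eqref{eq:CS} to $t_2,\dots,t_d$. For $\bsy=\bst^1-\bst^0$, put $\bsy_\omega=(\omega_jy_j)_j$ and
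\[ \Phi_{\bsy}(\bst)=\prod_{\omega\in\{0,1\}^{d-1}}\mathcal C^{|\omega|}\Phi(\bst+\bsy_\omega). \]
For fixed $\bsy$, the vector $\bst^0$ ranges over a box with sides at most $T$. We expand $\Phi_{\bsy}$ in the characters $e(\bsx\cdot\bst)$ of $\mathcal G$, where $\bsx\in M^{-\top}\ZZ^{d-1}/\ZZ^{d-1}$.

The sum of such a character over the box has absolute value at most $\prod_j\min(T,1/\mathrm{dist}(x_j,\ZZ))$. Distinct points $\bsx$ are at distance $\gg1/\|M\|\ge R^{-O(1)}/T$ on the torus, so a cube of side $1/T$ contains $R^{O(1)}$ of them. The sum of these bounds over $\bsx$ is therefore at most $R^{O(1)}(T\log T)^{d-1}$. As $\log T\le R$, we conclude that
\begin{equation}\label{eq:complete}
\Big|\EE_{\bst}\Phi\prod_{j=2}^dF_j\Big|^{2^{d-1}}\le R^{O(1)}\,\EE_{\bsy}\max_{\bsx}|\widehat{\Phi_{\bsy}}(\bsx)|.
\end{equation}
Here $\bsy$ is uniform among the integer vectors with $\|\bsy\|<T$, and Fourier coefficients are averages over $\mathcal G$.

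\smallskip\noindent\emph{Step 3: the exceptional primes.}
Let $M'$ be $M$ without its last column, and put
\[ \Delta=\det(M'\ \ \bsu)\prod_{\omega\ne0}\det(M'\ \ \bsy_\omega). \]
Let $q$ be the product of the primes that divide $D$ but not $\Delta$. We show that
\begin{equation}\label{eq:weil}
\max_{\bsx}|\widehat{\Phi_{\bsy}}(\bsx)|\ll q^{-1/4}.
\end{equation}
If $\mathcal G$ is not cyclic, then $\Phi=0$. Otherwise fix an isomorphism $\iota:\mathcal G\to\ZZ/D\ZZ$. Each Fourier coefficient has the form $D^{-1}\sum_se(F(s)/D)$, where
\[ F(s)=ks\pm\iota(\bsu)\sum_\omega\frac{(-1)^{|\omega|}}{s+\iota(\bsy_\omega)} \]
for some integer $k$, and $s$ runs over the residues for which all denominators are units. By the Chinese remainder theorem, this is a product of normalized sums modulo the prime powers $p^i$ exactly dividing $D$, with $F$ multiplied by units. Each factor has absolute value at most $1$.

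Let $p\mid q$. Modulo $p$, the map $\iota$ is a nonzero linear form that vanishes on the columns of $M'$. Since $p\nmid\Delta$, it vanishes neither at $\bsu$ nor at any $\bsy_\omega$ with $\omega\ne0$. So $F$ has a simple pole at $0$ modulo $p$.

For $i=1$ we use Weil's bound \cite{Bo66}: the complete exponential sum of a rational function over $\mathbb F_p$ with a simple pole is $O(\sqrt p)$, with a constant depending only on the degree. Omitting $O(1)$ further residues does not affect this, so the factor is $O(p^{-1/2})$. For $i\ge2$ we have
\[ F(s+p^{i-1}s')\equiv F(s)+p^{i-1}s'F'(s)\pmod{p^i}. \]
Summation over $s'$ leaves only those $s$ with $F'(s)\equiv0\pmod p$. The function $F'$ has bounded degree and a double pole at $0$ modulo $p$, so it has $O(1)$ zeros. The factor is then $O(1/p)$. Multiplying the bounds $\min(1,O(p^{-1/2}))$ over $p\mid q$ proves \eqref{eq:weil}.

\smallskip\noindent\emph{Step 4: averaging over the modulus.}
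Since $\bsu\ne\bszero$, $\Delta$ is a nonzero polynomial of bounded degree in $M'$ and $\bsy$. It vanishes with probability $O(1/T)$. Fix $M'$ and $\bsy$ with $\Delta\ne0$. Then $\det M$ is a nonzero linear form in the last column of $M$, while $\Delta$ does not depend on that column. Hence $D$ takes each value with probability at most $2/T$.

There is $C'=O(1)$ with $D\le T^{C'}$ and $T|\Delta|\le T^{C'}$. For a given value $q\le T^{1/2}$, all prime factors of $D$ must divide the fixed nonzero integer $q\Delta$. With $\sigma=1/(8C')$, the number of such $D$ is at most
\[ T^{C'\sigma}\prod_{p\mid q\Delta}(1-p^{-\sigma})^{-1}\ll T^{C'\sigma}|q\Delta|^\sigma\le T^{1/4}. \]
Thus $q\le T^{1/2}$ has probability $O(T^{-1/4})$. By \eqref{eq:weil}, the mean over $M$ of the right side of \eqref{eq:complete} is at most $R^{O(1)}T^{-1/8}$. Jensen's inequality gives the required bound with $c=2^{-d-2}$.
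\end{proof}

\subsection{Combining the two cases}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
The statement is invariant under permutations of the coordinates, so let $a_1\ge a_2\ge\dots\ge a_d$. If $a_2\ge2C_1m$, the claim follows for large $K$ from Lemma~\ref{lem:two} with $R=2^{2m}$.

Now let $a_2<2C_1m$, and put $\theta=2^{a_1+1}/X$. For a lattice \eqref{eq:rank1} with $N\ge X$, we count the nonzero vectors $(k_1,\bsu)\in L\cap2B_{\bsa}$. There are $O(2^{|\bsa|-a_1})$ possible $\bsu$. The value $\bsu=\bszero$ contributes at most $2\theta$ vectors. If $\theta\ge1/8$, every other value contributes $O(\theta)$ as well, and $\phi_{\bsa}(L)\ll\beta_{\bsa}2^{|\bsa|-a_1}\theta\ll\delta_{\bsa}$.

If $\theta<1/8$, let $J=\lfloor1/(4\theta)\rfloor$. A value $\bsu\ne\bszero$ contributes at most
\[ \II\big(\mathrm{dist}(\bsu\cdot\bsxi,\ZZ)\le\theta\big)\ll\Big|\frac1J\sum_{i=0}^{J-1}e(i\bsu\cdot\bsxi)\Big|^2=\sum_{|i|<J}\frac{J-|i|}{J^2}\,e(i\bsu\cdot\bsxi). \]
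The coefficients on the right have sum $1$, and the constant term is $O(\theta)$. For some integer $C_3=O(1)$, the number of vectors $\bsu$ and all norms $\|i\bsu\|$ are at most $2^{C_3m}$. Take $R=2^{(C_3+2)m}$. If $K\ge C_2(C_3+2)+1$, every $\bsa'\in S$ satisfies
\[ \|\bsa'\|\le n+\kappa^2-Km\le n-C_2\log R. \]
Lemma~\ref{lem:one} then applies to all terms with $i\ne0$ and yields
\[ \av{\phi_{\bsa}G_S}\ll\beta_{\bsa}2^{|\bsa|-a_1}\theta\av{G_S}+2^{C_3m}R^{-1}\ll\delta_{\bsa}\av{G_S}+2^{-2m}. \]
The proposition follows for large $K$ and $n$.
\end{proof}

\begin{remark}
The exponent $d-3/2$ results from the additive error in Proposition~\ref{prop:main}. A gap of order $m$ between the boxes gives an error of $2^{-m}$. The induction in Corollary~\ref{cor:exist} has about $n/m$ steps, and each step may halve the remaining mass. This forces $m\gg\sqrt n$. An estimate with a relative error and a gap of $n^{o(1)}$ would give the exponent $d-2+o(1)$, but we have not proved such an estimate.
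\end{remark}

\end{document}
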